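\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\KM}{\mathbf K^{M}}
\newcommand{\KMW}{\mathbf K^{MW}}
\DeclareMathOperator{\Um}{Um}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\MSE}{MSE}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\rad}{rad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
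\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[The exact range of Murthy's conjecture]{The orbit space of unimodular rows and the exact range of Murthy's complete intersection conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I$ be an ideal in a polynomial ring $A$ over an infinite perfect field, and let $d=\dim A/I$. For $r\geq 3$ and $d\leq 2r-4$ we attach to any $r$ generators of $I/I^2$ an element of van der Kallen's group $\Um_r(A/I)/\E_r(A/I)$, which vanishes if and only if they lift to generators of $I$. We deduce that, over an algebraically closed field in which $d!\neq 0$, one has $\mu(I)=\mu(I/I^2)$ whenever $\mu(I/I^2)\geq d$. This lowers Mohan Kumar's bound of 1978 by two, and we show that it cannot be lowered further.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that a compact submanifold $Z$ of codimension $r$ in Euclidean space comes with a framing of its normal bundle. Push $Z$ off itself along the first vector of the framing. In the stable range, the way in which the displaced copy links $Z$ is recorded by an element of the cohomotopy group $\pi^{r-1}(Z)$. This element is zero if the framing comes from $r$ global equations for $Z$.

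In Algebra the problem of finding such equations was raised by M. P. Murthy in \cite{Mu}. Let $I$ be a proper ideal of $A=k[x_1,\dots,x_n]$, with $k$ a field, and let $\mu$ denote the least number of generators. His question has become known as the conjecture that $\mu(I)=\mu(I/I^2)$. For a smooth subvariety of $\Aff^n$ with trivial normal bundle, it asks for the subvariety to be a complete intersection. Put $r=\mu(I/I^2)$ and $d=\dim A/I$. The equality has been proved in the following cases:
\begin{itemize}
\item[1.] $r\leq 2$, as a consequence of the Quillen--Suslin theorem.
\item[2.] $r\geq d+2$, by N. Mohan Kumar \cite{MK1} (see also S. Mandal \cite{Ma1}).
\item[3.] $r\geq d+1$ and $k=\overline{\mathbb F}_p$, by M. K. Das \cite{Das}.
\end{itemize}
J. Fasel brought $\Aff^1$-homotopy to the problem in \cite{Fa2}. That paper claimed that generators of $I/I^2$ always lift to generators of $I$, a claim which had to be withdrawn; see its erratum and \cite{Ma2}. For $r=2$ an obstruction to lifting, in $\operatorname{SK}_1(A/I)$, had been noticed by S. M. Bhatwadekar and R. Sridharan (\cite{BS}, Example 3.15).

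The algebraic counterpart of $\pi^{r-1}$ is the orbit space $\MSE_r(B)=\Um_r(B)/\E_r(B)$. W. van der Kallen \cite{vdK} showed that it is an abelian group when $r\geq3$ and $\dim B\leq 2r-4$. For affine algebras of dimension $d$, A. Gupta, A. Garge and R. A. Rao \cite{GGR} studied these groups in the sizes $d+1$ and $d$, by the methods which show that stably free modules are free.

In \S4 we show that, in the whole of van der Kallen's range, his group carries the complete obstruction to lifting. Let $k$ be infinite and perfect. To a set $\omega$ of $r$ generators of $I/I^2$ we attach a class
$$\lambda(I,\omega)\in\MSE_r(A/I).$$
We prove in Theorem \ref{obstruction} that \emph{$\omega$ lifts to a set of generators of $I$ if and only if $\lambda(I,\omega)$ is trivial}. We also prove that $I$ has $r$ generators as soon as $\lambda(I,\omega)$ is the class of a row $(b_1^{(r-1)!},b_2,\dots,b_r)$. No condition is put on the singularities of $A/I$ or on the height of $I$.

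From this we deduce our main result (Theorems \ref{dplusone} and \ref{main}). \emph{The equality $\mu(I)=\mu(I/I^2)$ holds in each of the following cases:}
\begin{itemize}
\item[1.] \emph{$k$ is algebraically closed and $r\geq d+1$.}
\item[2.] \emph{$k$ is algebraically closed, $d!\in k^\times$ and $r\geq d$.}
\item[3.] \emph{$k$ is infinite and perfect, $\mathrm{c.d.}\,k\leq1$, $d!\in k^\times$ and $r\geq d+1$.}
\end{itemize}
Thus a smooth complex $d$-fold in $\Aff^{2d}$ or $\Aff^{2d+1}$ with trivial normal bundle is a complete intersection. In \S8 we show that the bounds in cases 2 and 3 are sharp for every $r\geq3$. So over an algebraically closed field of characteristic zero \emph{Murthy's conjecture holds for the pair $(r,d)$ if and only if $r\leq2$ or $r\geq d$}. It holds for all proper ideals in $n$ variables if and only if $n\leq5$.

The proof replaces the singular scheme $Z=\Spec A/I$ by its Zariski neighbourhoods in $\Aff^n$. These are smooth, so the obstruction theory of F. Morel \cite{Mo} and Asok--Fasel \cite{AF} applies to them. We show in \S3 that in the limit they have cohomological dimension at most $d$, and that their $d$-th cohomology with coefficients in Milnor $K$-theory is divisible, prime to the characteristic, if $k$ is algebraically closed. Excision then moves the obstructions from $\Aff^n\setminus Z$ to these neighbourhoods. The use of Suslin's factorial rows to produce generators of an ideal goes back to M. Boraty\'nski \cite{Bo}. For $r=d$ we need the theorem of Fasel--Rao--Swan \cite{FRS} on rows of length $d$ without their smoothness hypothesis, and we prove the required form in \S6.

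The introduction of \cite{GGR} draws attention to smooth affine algebras of dimension $d$ over a field with $\mathrm{c.d.}_2\,k=2$. There the group structure on $\MSE_{d+1}$ is nice for $d\geq3$, and the freeness of stably free modules of rank $d$ is left open. The rows used in \S8 show that such modules need not be free, for any $d\geq2$ (Corollary \ref{cdtwo}).

\section{Preliminaries}

Rings are commutative with $1$, and $\rad B$ is the Jacobson radical of $B$. For rows $v,w\in B^r$ we write $v\sim w$ if $w\in v\E_r(B)$. The set $\MSE_r(B)$ is pointed by the class of $e_1=(1,0,\dots,0)$. A unimodular row is called \emph{factorial} if it has the form $(b_1^{(r-1)!},b_2,\dots,b_r)$. We recall (\cite{Su1}, Theorem 2).

\begin{theorem}[Suslin]\label{suslin}
A factorial row of length $r\geq2$ is the first row of a matrix in $\SL_r(B)$.
\end{theorem}

\begin{lemma}\label{radical}
Let $f\in B^r$, $r\geq2$, and let $\mathfrak a$ be the ideal generated by its entries. Let $\mathfrak b$ be an ideal with $\mathfrak{ab}\subset\rad B$. If $f'\equiv f$ modulo $\mathfrak a^2\mathfrak b$, then $f'\sim f$. In particular $\MSE_r(B)\to\MSE_r(B/\mathfrak b)$ is bijective for $\mathfrak b\subset\rad B$.
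\end{lemma}

\begin{proof}
Equivalent rows generate the same ideal, so we may change one coordinate at a time, say the first. Modulo $(f_2,\dots,f_r)$ we have $f_1'\equiv f_1+cf_1^2$ with $c\in\mathfrak b$. The element $u=1+cf_1$ is a unit, and
$$(f_1,f_2)\begin{pmatrix}u&cu^{-1}f_2\\0&u^{-1}\end{pmatrix}=(uf_1,f_2).$$
This matrix is elementary by Whitehead's lemma. For the last assertion take $\mathfrak a=B$, and note that unimodular rows and elementary matrices lift from $B/\mathfrak b$.
\end{proof}

From now on $A=k[x_1,\dots,x_n]$, $I$ is a non-zero proper ideal of $A$, and $d=\dim A/I$. If $f\in I^r$ generates $I/I^2$, then by Nakayama's lemma it generates $I_h$ for some $h\in1+I$. The next lemma is the usual patching argument (\emph{cf.} \cite{Bo}, \cite{MK1}, \cite{Ma1}).

\begin{lemma}\label{patch}
Let $f\in I^r$ generate $I_h$, where $h'=1-h$ is a non-zero element of $I$.
\begin{enumerate}[(a)]
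\item If the kernel of $f:A_{hh'}^r\to A_{hh'}$ is extended from a projective $A_{h'}$-module, then $\mu(I)\leq r$. This is always so when $r\leq2$.
\item If $f\sim v$ over $A_{hh'}$ for some $v\in\Um_r(A_{h'})$, then $I$ is generated by a row congruent to $f$ modulo $I^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $P'$ be that $A_{h'}$-module. The surjections $f:A_h^r\to I_h$ and $P'\oplus A_{h'}\to A_{h'}=I_{h'}$ are isomorphic over $A_{hh'}$. They patch to a surjection $P\to I$ with $P$ projective of rank $r$, and $P$ is free by the Quillen--Suslin theorem. If $r\leq2$, the kernel is stably free of rank at most one, hence free.

(b) We use Quillen's splitting \cite{Q}. Choose $\varepsilon(T)\in\E_r(A_{hh'}[T])$ with $\varepsilon(0)=1$ and $v=f\varepsilon(1)$. Write $1=b+c$ with $b\in h'^NA$, $c\in h^NA$. For $N$ large, $\varepsilon_1=\varepsilon(b)$ lies in $\SL_r(A_h)$ and is the identity modulo $h'$, while $\varepsilon_2=\varepsilon(b)^{-1}\varepsilon(b+c)$ lies in $\SL_r(A_{h'})$. The row $f\varepsilon_1=v\varepsilon_2^{-1}$ has entries in $A_h\cap A_{h'}=A$. It generates $I$ and is congruent to $f$ modulo $I^2$.
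\end{proof}

Until the end of \S7 the field $k$ is infinite and perfect. \emph{Spaces} are objects of the $\Aff^1$-homotopy category over $k$. Homotopy sheaves $\pi_i$, connectivity, fibres, the simplicial suspension $\Sigma$ and its adjoint $\Omega$ are all taken in this category. We write $[-,-]$ for free and $[-,-]_\bullet$ for pointed homotopy classes. Cohomology is Nisnevich cohomology unless it is marked otherwise.

Let $S_r=\Aff^r\setminus0$, pointed by $e_1$, and let $Q_r\subset\Aff^{2r}$ be the quadric $\sum x_iy_i=1$. The projection $Q_r\to S_r$ is a weak equivalence. Define $\psi_m:S_r\to S_r$ by $\psi_m(x)=(x_1^m,x_2,\dots,x_r)$. We shall use the following facts.

\begin{itemize}
\item[(H1)] (\cite{Mo}, Chapters 5 and 6.) The sheaves $\pi_i$, $i\geq2$, are strictly $\Aff^1$-invariant. Such sheaves form an abelian category. Their cohomology on a smooth scheme is computed by a Gersten complex, so a class in $H^i$ is supported on a closed subset of codimension $i$.
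\item[(H2)] (\cite{Mo}, \S6.3.) The Hurewicz theorem holds, and cofibres, suspensions and smash products obey the usual connectivity estimates. One has $S_r\simeq\Sigma^{r-1}\mathbb G_m^{\wedge r}$. For $i\geq2$, $j\geq1$ the space $\Sigma^i\mathbb G_m^{\wedge j}$ is $(i-1)$-connected with $\pi_i=\KMW_j$, on which a self-map acts by its degree in $GW(k)$. If $k$ is algebraically closed, then $GW(k)=\ZZ$ and $\psi_m$ has degree $m$.
\item[(H3)] (\cite{Mo}, Theorem 6.61; \cite{AWW}, Theorem 1.) If $\cY$ is pointed and $(r-2)$-connected, $r\geq3$, then the fibre of $\sigma:\cY\to\Omega\Sigma\cY$ is $(2r-4)$-connected. For $r=3$ there is an exact sequence
$$\pi_5(\Sigma\cY\wedge\cY)\to\pi_3(\cY)\to\pi_3(\Omega\Sigma\cY)\to0.$$
\item[(H4)] (\cite{Mo}, Chapter 8; \cite{AHW}; \cite{Fa1}; \cite{Vo}.) Let $U=\Spec B$ be smooth. Then $[U,B\!\GL_j]$ is the set of isomorphism classes of projective $B$-modules of rank $j$. For $j\geq3$ one has $[U,S_j]=\MSE_j(B)$ and $[U,\SL_j]=\SL_j(B)/\E_j(B)$, and the first row gives a fibre sequence $\SL_{j-1}\to\SL_j\to S_j$.
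\item[(H5)] (\cite{Mo}, Appendix B; \cite{AF}, \S6.1.) Let $\cE\to\cE'$ be a map of pointed simply connected spaces with simply connected fibre $\Phi$. Then $\cE$ is the homotopy limit of a tower $\dots\to\cE_2\to\cE_1=\cE'$, where $\cE_i$ is the fibre of a map $\cE_{i-1}\to K(\pi_i\Phi,i+1)$.
\end{itemize}

\section{On the cohomology of Zariski neighbourhoods}

Put $X=\Aff^n$, and let $Z\subset X$ be the zero set of $I$. By a \emph{neighbourhood} we mean an open set $U=\Spec A_h$ with $h\in1+I$. These are cofinal among the open sets containing $Z$. Their rings have colimit $R=A_{1+I}$, and $IR\subset\rad R$. For a strictly $\Aff^1$-invariant sheaf $M$ and a space $\cY$ we put
$$\cH^i(M)=\varinjlim_U H^i(U,M),\qquad \cN(\cY)=\varinjlim_U\,[U,\cY].$$
By (H4) and Lemma \ref{radical} we have, for $r\geq3$,
\begin{equation}\label{rows}
\cN(S_r)=\MSE_r(R)=\MSE_r(A/I).
\end{equation}
Write $X^\circ=X\setminus Z$ and $U^\circ=U\setminus Z$. Excision gives $X^\circ/U^\circ\cong X/U$. Since $H^i(X,M)=0$ for $i\geq1$, we get isomorphisms
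\begin{equation}\label{excision}
H^{i+1}(X^\circ,U^\circ;M)\cong H^{i+1}_{X\setminus U}(X,M)\cong H^i(U,M),\qquad i\geq1,
\end{equation}
which are compatible with shrinking $U$.

The first lemma adapts the projection argument of Quillen and Gabber (see \cite{CHK}) to a closed set of positive dimension.

\begin{lemma}\label{vanish}
$\cH^i(M)=0$ for $i>d$. Consequently the functor $\cH^d$ is right exact.
\end{lemma}

\begin{proof}
Let $c\in H^i(U,M)$. By (H1) it comes from $H^i_{Y\cap U}(U,M)$, where $Y\subset X$ is closed of codimension $i$ and $Y\cap U$ is dense in $Y$. The closed set $Y_0=Y\setminus U$ is disjoint from $Z$, and
$$\dim(Y_0\times Z)\leq(n-i-1)+d\leq n-2.$$
So the map $Y_0\times Z\to\PP^{n-1}$, $(y,z)\mapsto[y-z]$, is not dominant. As $k$ is infinite, there is a linear projection $\pi:X\to\Aff^{n-1}$ which is finite on $Y$ and satisfies $\pi(Y_0)\cap\pi(Z)=\emptyset$.

Put $D=\Aff^{n-1}\setminus\pi(Y_0)$. The open set $\pi^{-1}(D)=\Aff^1_D$ contains $Z$. The set $Y'=Y\cap\Aff^1_D$ lies in $U$, and it is closed in $\PP^1_D$ because it is finite over $D$. Hence
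$$H^i_{Y'}(U\cap\Aff^1_D,M)=H^i_{Y'}(\PP^1_D,M).$$
So on $U\cap\Aff^1_D$ the class $c$ agrees with a class $c'\in H^i(\PP^1_D,M)$ which vanishes on the section $\infty$. By homotopy invariance $c'$ vanishes on $(\PP^1\setminus0)_D$, hence on the section $1$, hence on $\Aff^1_D$. Thus $c$ vanishes on $U\cap\Aff^1_D$.
\end{proof}

\begin{lemma}\label{divisible}
Let $k$ be algebraically closed of characteristic $\neq2$, let $d\geq1$, and let $m\geq1$ be invertible in $k$. Then $\cH^d(\KM_q)$ and $\cH^d(\KMW_q)$ are $m$-divisible for all $q\geq1$.
\end{lemma}

\begin{proof}
We compute with Rost's cycle complexes \cite{Ro}. Let $c\in H^d(U,\KM_q)$. Its image under \eqref{excision} is represented by a cycle $\beta$ on a reduced closed set $Y\subset X\setminus U$ of pure dimension $n-d-1$. Let $W=Y\times\Aff^1$, with coordinate $t$ on $\Aff^1$, and let $\beta_W$ be the pull-back of $\beta$. For $e,e'\in k^n$ consider
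$$\rho:W\to X,\qquad \rho(y,t)=y+te+t^2e'.$$
Note that $t\neq0$ on $\rho^{-1}(Z)$. We claim that for general $(e,e')$:
\begin{enumerate}[(i)]
\item $\rho$ is finite;
\item $\rho^{-1}(Z)$ is finite, and $\rho$ is unramified at its points;
\item $\rho$ is injective on $\rho^{-1}(Z)$.
\end{enumerate}
Take a non-zero polynomial $P$ vanishing on $Y$. If its leading form does not vanish at $e'$, then $P(\rho-te-t^2e')=0$ is an integral equation for $t$ over $A$. This gives (i).

The variety of all $(y,t,z,e,e')$ with $\rho(y,t)=z\in Z$ is isomorphic to $Y\times\mathbb G_m\times Z\times\Aff^n$, the last coordinate being $\partial\rho/\partial t=e+2te'$. It has dimension $2n$. The subset where $y$ is a singular point of $Y$, or where $e+2te'\in T_yY$, has smaller dimension. This gives (ii).

If two distinct points $(y,t)$, $(y',t')$ have the same image $z\in Z$, then $t$ and $t'$ are distinct and non-zero, so $(y,t,y',t',z)$ determines $(e,e')$. These tuples form a variety of dimension $2n-d<2n$. This gives (iii).

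By the claim, the fibre of $\rho$ over a closed point of $Z$ is empty or one reduced point. By Nakayama's lemma, $R\to R'=\cO(W)\otimes_AR$ is onto. The ring $R'/IR'$ is artinian with residue fields $k$, so the unit $t$ is an $m$-th power in it. As $IR'\subset\rad R'$, we can write $t=u^m\rho^*\theta$ with $u\in R'^\times$ and $\theta\in1+IR$. Shrink $U$ so that this equation holds on $\rho^{-1}(U)$, with $u$ a unit there and $\theta$ a unit on $U$.

The chain $\rho_*(\{t\}\beta_W)$ on $X$ has boundary $\pm\beta$, so its restriction to $U$ represents $\pm c$. By the projection formula
$$\pm c=m\,[\rho_*(\{u\}\beta_W)]+\{\theta\}\cdot[\rho_*\beta_W]|_U.$$
The last term is zero, since $[\rho_*\beta_W]\in H^d(X,\KM_{q-1})=0$. So $\cH^d(\KM_q)$ is $m$-divisible.

In particular $\cH^d(\KM_j/2)=0$ for all $j\geq1$, by right exactness. The kernel of $\KMW_q\to\KM_q$ is $\mathbf I^{q+1}$, and $\mathbf I^j/\mathbf I^{j+1}=\KM_j/2$ (see \cite{Mo}, \cite{OVV}). For $j>n$ the sheaf $\mathbf I^j$ vanishes on schemes \'etale over $X$, their function fields being $C_n$. Hence $\cH^d(\mathbf I^{q+1})=0$ and $\cH^d(\KMW_q)\cong\cH^d(\KM_q)$.
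\end{proof}

\begin{definition}
We say that $\varphi\in[U^\circ,\cY]$ \emph{extends} if, after shrinking $U$, it is the restriction of an element of $[X^\circ,\cY]$.
\end{definition}

\begin{lemma}\label{lift}
Let $p:\cE\to\cE'$ be a map as in {\rm(H5)}, with fibre $\Phi$.
\begin{enumerate}[(a)]
\item If $\cH^{i+1}(\pi_i\Phi)=0$ for all $i\geq2$, then $\cN(\cE)\to\cN(\cE')$ is onto.
\item If $\cH^i(\pi_i\Phi)=0$ for all $i\geq2$, then $\cN(\cE)\to\cN(\cE')$ is injective, and $\varphi\in[U^\circ,\cE]$ extends whenever $p\varphi$ does.
\end{enumerate}
\end{lemma}

\begin{proof}
We lift through the tower of (H5). At the $i$-th stage the obstruction to lifting a map from $U$ lies in $H^{i+1}(U,\pi_i\Phi)$. The obstruction to lifting a homotopy, with given lifts at its ends, lies in $H^i(U,\pi_i\Phi)$. The obstruction to lifting a map from $X^\circ$, with a given lift on $U^\circ$, lies in $H^{i+1}(X^\circ,U^\circ;\pi_i\Phi)$, which is $H^i(U,\pi_i\Phi)$ by \eqref{excision}. In each case the hypothesis lets us kill the obstruction by shrinking $U$. For $i>n$ these groups are already zero. So $U$ is shrunk only finitely often, and we obtain a lift to the homotopy limit.
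\end{proof}

\section{An obstruction class in $\Um_r(A/I)/\E_r(A/I)$}

Let $\cY$ be a pointed simply connected space. The cofibre sequences of the pairs $(X^\circ,U^\circ)$ and $(X,U)$ give exact sequences
$$[X^\circ,\Omega\Sigma\cY]\to[U^\circ,\Omega\Sigma\cY]\xrightarrow{\ \delta^\circ\ }[X^\circ/U^\circ,\Sigma\cY]_\bullet,$$
$$[X,\Omega\Sigma\cY]\to[U,\Omega\Sigma\cY]\xrightarrow{\ \delta\ }[X/U,\Sigma\cY]_\bullet\to[X,\Sigma\cY].$$
Here $\delta$ is the orbit map of the base point for an action of the group $[U,\Omega\Sigma\cY]$. The outer terms of the second sequence are trivial, because $X\simeq\Spec k$ and $\Sigma\cY$ is simply connected. So $\delta$ is bijective. By excision $\delta$ and $\delta^\circ$ have the same target. For $\varphi\in[U^\circ,\cY]$ we put
$$o(\varphi)=\delta^{-1}\delta^\circ(\sigma\varphi)\in\cN(\Omega\Sigma\cY).$$
This class is unchanged by shrinking $U$, and it is natural for pointed maps of $\cY$. By the first sequence,
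\begin{equation}\label{stable}
o(\varphi)\text{ is trivial if and only if }\sigma\varphi\text{ extends.}
\end{equation}

\begin{lemma}\label{range}
Let $\cY$ be $(r-2)$-connected, $r\geq3$. If $d\leq2r-3$, then $\sigma_*:\cN(\cY)\to\cN(\Omega\Sigma\cY)$ is onto. If $d\leq2r-4$, then $\sigma_*$ is bijective, and $\varphi\in[U^\circ,\cY]$ extends if and only if $o(\varphi)$ is trivial.
\end{lemma}

\begin{proof}
By (H3) the fibre of $\sigma$ has $\pi_i=0$ for $i\leq2r-4$. Apply Lemmas \ref{vanish} and \ref{lift}, and \eqref{stable}.
\end{proof}

Now let $\omega$ be a row of $r\geq3$ generators of $I/I^2$, and lift it to $f\in I^r$. On a small neighbourhood $U$ the row $f$ generates $I$, and so defines a morphism $f:U^\circ\to S_r$. Any other lift is elementarily equivalent to $f$ over $R$, by Lemma \ref{radical} with $\mathfrak b=R$. It is therefore homotopic to $f$ after shrinking $U$. Hence $o(f)$ depends only on $\omega$.

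\begin{definition}
For $d\leq2r-4$ we put $\lambda(I,\omega)=\sigma_*^{-1}o(f)$. By \eqref{rows} this is an element of $\MSE_r(A/I)$.
\end{definition}

Let $j:S_r\to\cC_r$ be the homotopy cofibre of $\psi=\psi_{(r-1)!}:S_r\to S_r$. The space $\cC_r$ is $(r-2)$-connected by (H2). The next lemma needs no bound on $d$.

\begin{lemma}\label{cone}
\begin{enumerate}[(a)]
\item If $o(f)=\sigma_*[v]$ for a factorial row $v$ over $A/I$, then $o(jf)$ is trivial.
\item If $jf$ extends, then $\mu(I)\leq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $[v]=\psi b$ for some $b\in\cN(S_r)$. By naturality $o(jf)=\sigma_*(j\psi b)$, and $j\psi$ is null.

(b) Let $\kappa:S_r\to B\!\GL_{r-1}$ classify the kernel of the tautological row $\cO^r\to\cO$. By Theorem \ref{suslin} the bundle classified by $\kappa\psi$ is trivial on $Q_r\simeq S_r$. So $\kappa\psi$ is null, and $\kappa$ factors through $j$. Hence $\kappa f$ extends: for some $U=\Spec A_h$ it is the restriction of a map $X^\circ\to B\!\GL_{r-1}$. We may assume that $h'=1-h\neq0$. Restrict this map to the affine open set $\Spec A_{h'}\subset X^\circ$. By (H4) we get a projective $A_{h'}$-module which is isomorphic over $A_{hh'}$ to the kernel of $f$. Now apply Lemma \ref{patch}(a).
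\end{proof}

\begin{theorem}\label{obstruction}
Let $I$ be a non-zero proper ideal in a polynomial ring $A$ over an infinite perfect field. Let $\omega$ be a row of $r\geq3$ generators of $I/I^2$, and assume that $\dim A/I\leq2r-4$.
\begin{enumerate}[(a)]
\item $\omega$ lifts to a row of generators of $I$ if and only if $\lambda(I,\omega)=[e_1]$.
\item If $\lambda(I,\omega)$ is the class of a factorial row, then $I$ is generated by $r$ elements.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) By Lemma \ref{range}, $\lambda(I,\omega)=[e_1]$ if and only if $f$ extends. If the lift $f$ can be chosen to generate $I$, then it is a morphism $X^\circ\to S_r$, so it extends. Conversely, suppose that $f$ agrees on $U^\circ$ with a map $X^\circ\to S_r$, where $U=\Spec A_h$ and $h'=1-h\neq0$. By (H4) the restriction of this map to $\Spec A_{h'}$ is given by a row $v\in\Um_r(A_{h'})$, and $f\sim v$ over $A_{hh'}$. Apply Lemma \ref{patch}(b).

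(b) By Lemma \ref{cone}(a) the class $o(jf)$ is trivial. By Lemma \ref{range}, applied to $\cC_r$, the map $jf$ extends. Apply Lemma \ref{cone}(b).
\end{proof}

When $r\geq d+2$ the set $\MSE_r(A/I)$ is a point, and one recovers Mohan Kumar's theorem for these fields.

\section{Efficient generation: size $(d+1)$}

We recall what Suslin's cancellation arguments give.

\begin{lemma}[Suslin]\label{toprows}
Let $B$ be an affine algebra of dimension $d\geq2$ over an infinite perfect field $k$. Assume that $k$ is algebraically closed, or that $\mathrm{c.d.}\,k\leq1$ and $d!\in k^\times$. Then every element of $\MSE_{d+1}(B)$ is the class of a factorial row.
\end{lemma}

\begin{proof}
By Lemma \ref{radical} we may take $B$ reduced. Let $k$ be algebraically closed and $v\in\Um_{d+1}(B)$. By Swan's Bertini theorem \cite{Sw}, after an elementary transformation $B/(v_2,\dots,v_{d+1})$ is a finite product of copies of $k$. There $v_1$ is a $d!$-th power, and the assertion follows. The other case is established in the proof of (\cite{Su2}, Theorem 2.4); see the account of that proof in (\cite{FRS}, \S1).
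\end{proof}

\begin{theorem}\label{dplusone}
Let $I$ be a proper ideal of $A=k[x_1,\dots,x_n]$ and $d=\dim A/I$. Assume that $k$ is algebraically closed, or that $k$ is infinite and perfect with $\mathrm{c.d.}\,k\leq1$ and $d!\in k^\times$. If $I/I^2$ is generated by $r\geq d+1$ elements, then so is $I$.
\end{theorem}

\begin{proof}
We may assume that $I\neq0$ and, by Lemma \ref{patch}(a), that $r\geq3$. Then $d\leq r-1\leq2r-4$. Every element of $\MSE_r(A/I)$ is the class of a factorial row: by Lemma \ref{toprows} if $r=d+1$, and trivially if $r>d+1$. Apply Theorem \ref{obstruction}(b).
\end{proof}

\section{Injective stability and the Vaserstein symbol for singular threefolds}

In this section $k$ is algebraically closed of characteristic $\neq2,3$. Our aim is Proposition \ref{factorial}. For smooth algebras, and for normal algebras of dimension at least $4$, it is contained in the proof of (\cite{FRS}, Theorem 7.5), whose plan we follow. The arXiv version of \cite{Das} reports a communication from Rao that smoothness can be dropped from the threefold case of that theorem. We need a statement about elementary orbits, and so we give a proof.

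For smooth $B$ the following lemma is due to Rao and van der Kallen \cite{RvdK}.

\begin{lemma}\label{stability}
Let $B$ be an affine $k$-algebra of dimension at most $3$. Then $\SL_4(B)\cap\E(B)=\E_4(B)$, and the Vaserstein symbol $V:\MSE_3(B)\to W_E(B)$ is bijective.
\end{lemma}

\begin{proof}
Write $B=A/I$ with $I\neq0$, and use the notation of \S3. The space $\Omega S_5$ is $2$-connected with $\pi_3=\KMW_5$. By Lemmas \ref{vanish} and \ref{lift}, its map to $K(\KMW_5,3)$ induces a bijection
$$\cN(\Omega S_5)\cong\cH^3(\KMW_5).$$
On this group $\Omega\psi_{24}$ acts as multiplication by $24$, which is onto by Lemmas \ref{vanish} and \ref{divisible}. By Theorem \ref{suslin}, applied on $Q_5$, the map $\psi_{24}$ lifts to $\SL_5$. Hence $\cN(\Omega\SL_5)\to\cN(\Omega S_5)$ is onto. The fibre sequence in (H4) now shows that $\cN(\SL_4)\to\cN(\SL_5)$ has trivial kernel, that is,
$$\SL_4(R)\cap\E_5(R)=\E_4(R).$$
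Since $IR\subset\rad R$, the maps $\SL_i(R)\to\SL_i(B)$ are onto, with kernel contained in $\E_i(R)$. So the same equality holds for $B$. Also $\SL_5(B)\cap\E(B)=\E_5(B)$ by the Bass--Vaserstein stability theorem. This proves the first assertion.

The second follows as in (\cite{RvdK}, Corollary 3.5) or (\cite{GGR}, Theorem 5.3). Unimodular rows of length at least $5$ over $B$ are elementarily completable, and $\SL_{2i}(B)\cap\E(B)=\E_{2i}(B)$ for $i\geq2$. So by (\cite{SV}, Theorem 5.2) the symbol $V$ is onto, and its fibres are the orbits of $\SL_3(B)\cap\E(B)=\SL_3(B)\cap\E_4(B)$. These are the elementary orbits, by (\cite{GGR}, Lemma 5.2).
\end{proof}

We next recall three results from $K$-theory. Let $\ell$ be a prime invertible in $k$. Write $K/\ell$ and $G=GW^{[3]}/\ell$ for the spectra of $K$-theory and of the $3$-shifted Grothendieck--Witt theory with coefficients in $\ZZ/\ell$.

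\begin{itemize}
\item[(K1)] (\cite{FRS}, Theorem 4.4.) If $2\in B^\times$, then $W_E(B)$ is naturally a direct summand of $GW^{[3]}_1(B)$, namely the kernel of the Pfaffian.
\item[(K2)] (The homotopy fixed point theorem, \cite{BKSO}, \S2.) Let $B$ be a noetherian $k$-algebra of finite dimension whose residue fields have bounded $2$-cohomological dimension. As $-1$ is a square in $B$, the map $GW^{[3]}(B)\to K(B)^{hC_2}$ is an equivalence, $C_2$ acting by the shifted duality.
\item[(K3)] (Quillen--Lichtenbaum; \cite{Th}, \cite{RO}, \cite{CM}.) On affine $k$-algebras $L_{K(1)}K/\ell$ satisfies \'etale hyperdescent. If $\dim B\leq3$, the fibre of $K(B)/\ell\to L_{K(1)}K(B)/\ell$ has no homotopy in positive degrees.
\end{itemize}

We indicate where the bound in (K3) comes from. For a field of cohomological dimension at most $3$, the norm residue theorem shows that the fibre is built from the groups $H^p_{\mathrm{et}}(\mu_\ell^{\otimes i})$, $i<p\leq3$, placed in degrees $2i-p-1\leq0$. The bound passes to henselian local rings by rigidity \cite{Ga}, and to $B$ by Nisnevich descent. Smoothness plays no part.

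\begin{lemma}\label{witt}
Let $B$ be an affine $k$-algebra of dimension at most $3$. Then $W_E(B)$ is $\ell$-divisible.
\end{lemma}

\begin{proof}
Let $G^{\mathrm{et}}$ be the \'etale hypersheaf associated to $G$. By (K2) and (K3) there are natural maps
$$(K(B)/\ell)^{hC_2}\simeq G(B)\to G^{\mathrm{et}}(B)\to(L_{K(1)}K(B)/\ell)^{hC_2}.$$
Taking homotopy fixed points preserves the property of having no homotopy in positive degrees. So the composite is injective on $\pi_1$. Together with (K1) this gives injections
$$W_E(B)/\ell\hookrightarrow\pi_1G(B)\hookrightarrow\pi_1G^{\mathrm{et}}(B).$$
We show that the image is zero. By (K2) and the rigidity theorems of Gabber and Suslin (\cite{Ga}, \cite{Su3}), the \'etale homotopy sheaves of $G$ are the constant sheaves $\pi_qG(k)$. So there is a natural descent spectral sequence
$$H^p_{\mathrm{et}}(-,\pi_qG(k))\Longrightarrow\pi_{q-p}G^{\mathrm{et}}(-).$$
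Since $V$ is onto, every element of $W_E(B)$ is pulled back from the symbol $\xi$ of the tautological row on $Q_3$. The class $\xi$ vanishes at a $k$-point, and $Q_3$ has the \'etale cohomology of a $5$-sphere. So the image of $\xi$ has filtration at least $5$. The affine scheme $\Spec B$ has \'etale $\ell$-cohomological dimension at most $3$, so that step of the filtration is zero for $B$.
\end{proof}

\begin{proposition}\label{factorial}
Let $B$ be an affine $k$-algebra of dimension at most $r$, $r\geq3$, and let $m\geq1$ be invertible in $k$. Then every $v\in\Um_r(B)$ is elementarily equivalent to a row $(b_1^m,b_2,\dots,b_r)$.
\end{proposition}

\begin{proof}
Let $r=3$. By Lemmas \ref{stability} and \ref{witt} there is a row $b$ with $V(v)=mV(b)$. As $-1$ is a square, Rao's antipodal lemma (\cite{FRS}, Lemma 7.4) gives $mV(b)=V(b_1^m,b_2,b_3)$. The assertion follows since $V$ is injective.

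Let $r>3$. By prime avoidance, after an elementary transformation $v_r$ lies in no minimal prime of $B$. Apply induction to $(v_1,\dots,v_{r-1})$ over $B/(v_r)$, and lift the elementary matrix to $B$.
\end{proof}

\section{Efficient generation: size $d$}

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field, $I$ a proper ideal of $A=k[x_1,\dots,x_n]$, and $d=\dim A/I$. Assume that $d!\in k^\times$. If $I/I^2$ is generated by $r\geq d$ elements, then so is $I$.
\end{theorem}

\begin{proof}
By Lemma \ref{patch}(a) and Theorem \ref{dplusone} we may assume that $I\neq0$ and $r=d\geq3$. By Proposition \ref{factorial} every element of $\MSE_r(A/I)$ is the class of a factorial row. If $r\geq4$, then $d\leq2r-4$, and Theorem \ref{obstruction}(b) applies.

There remains the case $r=d=3$, just outside van der Kallen's range. Let $f\in I^3$ generate $I/I^2$, and put $\cC=\cC_3$. Since $d=2r-3$, Lemma \ref{range} still gives $o(f)=\sigma_*[v]$ for some row $v$, which we may take to be factorial. By Lemma \ref{cone}(a) and \eqref{stable}, the map $\sigma jf:U^\circ\to\Omega\Sigma\cC$ extends. By Lemma \ref{cone}(b) it is enough to show that $jf$ extends.

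Let $P_3$ denote the third Postnikov truncation. By (H3) the fibre of $P_3\cC\to P_3\Omega\Sigma\cC$ is $K(M,3)$, where $M$ is a quotient of $\pi_5(\Sigma\cC\wedge\cC)$. The map
$$\Sigma j\wedge j:\Sigma S_3\wedge S_3\to\Sigma\cC\wedge\cC$$
is a map of $4$-connected spaces with $5$-connected cofibre. By the Hurewicz theorem it is onto on $\pi_5$. Its composite with the degree $2$ map $\Sigma\psi_2\wedge1$ is null. So $M$ is a quotient of $\KMW_6/2$, and Lemmas \ref{vanish} and \ref{divisible} give $\cH^3(M)=0$.

By Lemma \ref{lift}(b) the composite of $jf$ with $\cC\to P_3\cC$ extends. The fibre of $\cC\to P_3\cC$ is $3$-connected. So by Lemma \ref{vanish} and Lemma \ref{lift}(b) once more, $jf$ extends.
\end{proof}

\begin{corollary}\label{few}
Let $k$ be algebraically closed of characteristic zero.
\begin{enumerate}[(a)]
\item If $I$ is a proper ideal of $k[x_1,\dots,x_n]$ with $\mu(I/I^2)\geq n-2$, then $\mu(I)=\mu(I/I^2)$. For $n\leq5$ this equality holds for every proper ideal.
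\item Let $Z\subset\Aff^n$ be a smooth closed subvariety of pure dimension $d$ with stably trivial tangent bundle. If $n\geq2d$ or $d\leq3$, then $Z$ is a complete intersection.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) We may assume that $I$ is not principal. Write $I=cJ$ with $J$ of height at least $2$. Then $I\cong J$, the module $J/J^2$ is a quotient of $I/I^2\cong J/cJ^2$, and $\dim A/J\leq n-2$. Apply Theorem \ref{main} to $J$. For $n\leq5$ the remaining ideals have $\mu(I/I^2)\leq2$, and Lemma \ref{patch}(a) applies.

(b) The conormal module is stably free of rank $r=n-d$. It is free if $r\leq1$; if $r\geq d$, by the cancellation theorems of Bass and Suslin; and if $(d,r)=(3,2)$, by \cite{FRS}. These cases cover the hypothesis. Apply Theorem \ref{main} if $r\geq d$, and Lemma \ref{patch}(a) otherwise.
\end{proof}

\section{Sharpness of the bounds}

In this section fields are arbitrary. As in Mohan Kumar's construction of stably free modules of prime rank \cite{MK2}, we detect a rational point on the complement of a divisor all of whose closed points have degree divisible by a fixed prime. Using a product of lines in place of a projective space lets us treat every rank.

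Fix $r\geq3$ and put $N=r-1$. Let $F$ be a field with a non-square $s$, and let $C$ be the complement in $\PP^1_F$ of the closed point $z^2=s$. The functions $u=1/(z^2-s)$ and $w=z/(z^2-s)$ identify $C$ with the conic $w^2=u+su^2$. Put $T=C^N$, $L=F(t)$ and $B=\cO(T)\otimes_FL$. Thus
$$B=L[u_1,w_1,\dots,u_N,w_N]/(g_1,\dots,g_N),\qquad g_i=w_i^2-u_i-su_i^2.$$
Consider the row
$$a=\Big(w_1,\dots,w_N,\ 1-(1-t)\prod_{i=1}^N(1+su_i)\Big).$$
On $T$ the equations $w_i=0$ define $2^N$ reduced points. The last entry of $a$ is $t$ at the origin and $1$ at the others. So the zero scheme of $a$ in $T\times\Aff^1$ is one reduced rational point, lying over $t=0$. In particular $a$ is unimodular over $B$.

Let $\tau(a)\in K_1(B)/\{\pm1\}$ be the torsion \cite{Mi} of the based acyclic Koszul complex $\Kos(a)$ over $B$. For $\alpha\in\GL_r(B)$ put $\vartheta(\alpha)=\sum_i(-1)^i[\Lambda^i\alpha]$.

\begin{lemma}\label{torsion}
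For no $\alpha\in\GL_r(B)$ does $\tau(a)\pm\vartheta(\alpha)$ lie in the image of $L^\times$.
\end{lemma}

\begin{proof}
Let $p_1,\dots,p_N,p_0$ be the pull-backs of the class of a rational point from the factors of $(\PP^1)^N\times\PP^1$. The divisors which are removed to obtain $T\times\PP^1$ are products of lines over $F(\sqrt s)$, with classes $2p_i$. So the localization sequence gives
$$K_0(T\times\PP^1)=\ZZ[p_0,\dots,p_N]/(p_0^2,\dots,p_N^2,\,2p_1,\dots,2p_N).$$
Let $\partial:K_1(B)\to K_0(T)\to p_0K_0(T\times\PP^1)$ be the boundary map at $t=0$, followed by the direct image. For $\alpha\in\GL_m(B)$ we have $\partial[\alpha]=m-[\cF_\alpha]$, where $\cF_\alpha$ is the bundle equal to $\cO^m$ off $T\times0$ and to $\alpha\cO^m$ near it. Thus $\partial(-1)=0$ and $\partial(L^\times)=\ZZ p_0$. The boundary of the torsion of a based complex defined over $\cO(T)[t]$ is, up to sign, the Euler characteristic of its homology along $t=0$. Hence
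$$\partial\tau(a)=p_0p_1\cdots p_N\notin\ZZ p_0.$$

It remains to show that $\partial\vartheta(\alpha)=0$ for $\alpha\in\GL_r(B)$. Since $\cF_{\Lambda^i\alpha}=\Lambda^i\cF_\alpha$, we have
$$\partial\vartheta(\alpha)=-\sum_i(-1)^i[\Lambda^i\cF_\alpha]=\pm\gamma^r([\cF_\alpha]-r).$$
The class $[\cF_\alpha]-r$ is an integral combination of classes $\cL p_0=\cL-\cL(-1)$, where $\cL$ is a line bundle restricted from $(\PP^1)^N$. As $p_0^2=0$, the total $\gamma$-operation is
$$\gamma_x(\cL p_0)=\frac{1+(\cL-1)x}{1+(\cL-1)x-\cL p_0x}=1+\frac{\cL p_0x}{1+(\cL-1)x}.$$
So $\gamma^r$ is additive on such combinations, and $\gamma^r(\cL p_0)=\cL p_0(1-\cL)^N$. Every element of the ideal $(p_1,\dots,p_N)$ has square zero. Since $1-\cL$ lies in this ideal and $N\geq2$, we are done.
\end{proof}

\begin{corollary}\label{cdtwo}
The row $a$ is not completable over $B$. In particular, for every $N\geq2$ there is a smooth affine algebra of dimension $N$ over the $C_2$ field $\mathbb C(s,t)$ with a non-free stably free module of rank $N$.
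\end{corollary}

\begin{proof}
If $a=e_1\alpha$ with $\alpha\in\GL_r(B)$, then $\Lambda\alpha:\Kos(a)\to\Kos(e_1)$ is an isomorphism. This gives $\tau(a)=\pm\vartheta(\alpha)$, contrary to Lemma \ref{torsion}.
\end{proof}

\begin{theorem}\label{sharp}
Let $r\geq3$, and assume one of the following:
\begin{enumerate}[(1)]
\item $k$ is any field, and $d=r+1$;
\item $k$ contains a non-square, and $d=r$;
\item $k=F(t)$, where $F$ contains a non-square, and $d=r-1$.
\end{enumerate}
Then there is a smooth closed subscheme of $\Aff^{d+r}_k$, of pure dimension $d$ and with trivial normal bundle, which is not a complete intersection. There is also an ideal $I_0$ in $d+r-1$ variables over $k$ with $\mu(I_0/I_0^2)=r<\mu(I_0)$.
\end{theorem}

\begin{proof}
In case (1) let $s,t$ be variables and $F=k(s)$. In case (2) let $s\in k=F$ be a non-square and $t$ a variable. In case (3) let $s\in F$ be a non-square. Let $A_0$ be the polynomial ring over $k$ in $x_1,y_1,\dots,x_N,y_N$ and in those of $s,t$ which are variables. It has dimension $d+r-1$.

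Put $u_i=tx_i$ and $w_i=1+ty_i$, and define $g_i$ and $a$ over $A_0$ by the formulas above. Let $\mathfrak g=(g_1,\dots,g_N)$, and let $\mathfrak a$ be the ideal of the entries of $a$. Since $g_1\equiv w_1\equiv1$ modulo $t$, the element $t$ is a unit modulo each of these ideals. Once $t$ is inverted, the $u_i,w_i$ are coordinates. In these coordinates the Jacobian criterion shows that $\mathfrak g$ and $\mathfrak a$ define smooth subschemes of codimension $N$ and $r$. The two ideals are comaximal, because the last entry of $a$ equals $1$ or $t$ wherever all the $g_i$ and $w_i$ vanish. Put
$$I_0=\mathfrak g\cap\mathfrak a\subset A_0,\qquad I=(\mathfrak g,x_0)\cap\mathfrak aA_0[x_0]\subset A_0[x_0].$$
Then $\mu(I_0/I_0^2)=r$. The ideal $I$ defines a smooth subscheme of pure dimension $d$, and $I/I^2$ is free of rank $r$. Setting $x_0=0$ maps $I$ onto $I_0$. So it is enough to show that $I_0$ is not generated by $r$ elements.

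Suppose that a row $f$ of length $r$ generates $I_0$. Localize $A_0$ to the polynomial ring $A_1=L[u_1,w_1,\dots,u_N,w_N]$, so that $A_1/\mathfrak g=B$. Write $f=a\beta$. The matrix $\beta$ is invertible modulo $\mathfrak a$, because $f$ generates the free module $\mathfrak a/\mathfrak a^2$. Likewise $f=(g_1,\dots,g_N)\alpha_0$, where $\alpha_0$ defines a surjection $B^r\to B^N$. Its kernel is stably free of rank one, hence free. So we can add a last row to $\alpha_0$ and get a square matrix $\alpha$, invertible modulo $\mathfrak g$, with $f=g\alpha$ for $g=(g_1,\dots,g_N,0)$.

Consider the chain map of complexes over $A_1$
$$\phi=(\Lambda\alpha,\Lambda\beta):\Kos(f)\to\Kos(g)\oplus\Kos(a).$$
At a prime containing $\mathfrak g$, the map $\Lambda\alpha$ is an isomorphism and $\Kos(a)$ is acyclic. At a prime containing $\mathfrak a$ the roles are reversed. At any other prime all three complexes are acyclic. So the cone of $\phi$ is acyclic, and its torsion comes from $K_1(A_1)=L^\times$.

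Now pass to $B$. The cone contains $\Kos(a)$ as a based acyclic subcomplex, and the quotient is the cone of the isomorphism $\Lambda\alpha$. By additivity its torsion is $\tau(a)\pm\vartheta(\alpha)$. This contradicts Lemma \ref{torsion}.
\end{proof}

Case (1) shows that Theorem \ref{main} is sharp. Case (2), with $k=\mathbb C(s)$, does the same for Theorem \ref{dplusone} over fields of cohomological dimension one. Case (3), with $k=\mathbb C(s,t)$, shows that Mohan Kumar's bound cannot be improved for fields of cohomological dimension two.

\begin{corollary}\label{exact}
Let $k$ be algebraically closed of characteristic zero.
\begin{enumerate}[(a)]
\item Fix $r\geq1$ and $d\geq0$. One has $\mu(I)=r$ for all ideals $I$ of polynomial rings $A$ over $k$ with $\mu(I/I^2)=r$ and $\dim A/I=d$ if and only if $r\leq2$ or $r\geq d$. The same criterion holds for the ideals of smooth subschemes of pure dimension $d$ and codimension $r$ with trivial normal bundle.
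\item One has $\mu(I)=\mu(I/I^2)$ for all proper ideals of $k[x_1,\dots,x_n]$ if and only if $n\leq5$.
\item All local complete intersections in $\Aff^n_k$ with trivial normal bundle are complete intersections if and only if $n\leq6$.
\end{enumerate}
\end{corollary}

\begin{proof}
The positive assertions follow from Lemma \ref{patch}(a), Theorem \ref{main} and Corollary \ref{few}(a); for (c), note that $r\geq3$ and $n\leq6$ force $d\leq r$. The negative ones follow from Theorem \ref{sharp}(1), since adjoining a variable raises $d$ and $n$ by one and changes neither $\mu(I)$ nor $\mu(I/I^2)$.
\end{proof}

\begin{question}
Does Theorem \ref{main} remain true for $r=d$ when $0<\operatorname{char}k\leq d$?
\end{question}

\end{document}
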